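\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{mtheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TED}{\textsf{TED}}
\newcommand{\ED}{\textsf{ED}}
\newcommand{\APSP}{\textsf{APSP}}
\newcommand{\ATED}{\textsf{All-Subtrees-TED}}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\simi}{\mathsf{sim}}
\newcommand{\sub}{\mathsf{sub}}
\newcommand{\lf}{\mathsf{l}}
\newcommand{\rt}{\mathsf{r}}
\newcommand{\sT}{\mathsf{T}}
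\newcommand{\TM}{\mathsf{T}_{\mathsf{MUL}}}
\newcommand{\TB}{\mathsf{T}_{\mathsf{BD}}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dd}{\,..\,}
\newcommand{\defproblem}[3]{\par\medskip\noindent\fbox{\begin{minipage}{.97\linewidth}
\textbf{#1}\\ \textbf{Input:} #2\\ \textbf{Output:} #3\end{minipage}}\par\medskip}
\newcommand{\question}[1]{\begin{center}\emph{#1}\end{center}}

\title{Faster Distance-Sensitive Tree Edit Distance\\ and Clique Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The tree edit distance (\TED) of two rooted ordered trees is the least cost of node insertions, deletions and relabelings that turn one tree into the other. For trees with $n\ge m$ nodes, \TED{} reduces to min-plus matrix multiplication, and the unweighted problem can be solved in time $n^{1+o(1)}m^{(1+\omega)/2}$, where $\omega$ is the matrix multiplication exponent [Nogler, Polak, Saha, Vassilevska Williams, Xu, Ye, STOC 2025]. If the distance is $k$, one can instead spend $\Ot(nk^2)$ time [Akmal, Jin, ICALP 2021] or $\Ot(n+k^6)$ time [Kociumaka, Shahali, 2025]. For unit costs, the only known lower bound has been the quadratic one that already holds for strings.

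We strengthen both main theorems of Nogler et al.\ by replacing $m$ with $w=\min(m,k)$. Weighted \TED{} reduces to $\Ot(n/w)$ times the cost of one $w\times w$ min-plus product, and unweighted \TED{} can be solved in time $\Ot(n\,w^{(1+\omega)/2+o(1)})$. With $\omega\le 9/4$, this lowers the bound $\Ot(nk^2)$ to $\Oh(nk^{1.626}\log^2 n)$.

We also prove the first conditional lower bound for unweighted \TED{} that goes beyond the one for strings. Under the clique hypotheses, the problem needs $n^{\omega-o(1)}$ time, and combinatorial algorithms need $nm^{2-o(1)}$ time, which is tight. Both bounds hold for \emph{unlabeled} trees. The gap between $n^\omega$ and $n^{(3+\omega)/2}$ remains open. However, we show that the all-subtrees version of \TED{} with bounded integer costs has exactly the same exponent as bounded-difference min-plus product.
\end{abstract}

\section{Introduction}

Tree Edit Distance (\TED) was posed in the 1970s~\cite{Sel77,Tai79} as the counterpart of string edit distance (\ED) for hierarchical data. The input consists of two rooted forests with ordered children and labeled nodes. We may relabel a node, delete a node and let its children take its place, or undo a deletion by inserting a node. Each operation has a cost that depends on the labels involved, and $\ed(\bF,\bF')$ is the least total cost of turning $\bF$ into $\bF'$. In the \emph{unweighted} problem every operation costs~$1$. Throughout, $n\ge m$ are the sizes of the forests and $k$ is their distance.

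Dynamic programming brought the running time down to $\Oh(n^3)$~\cite{Tai79,ZS89,Kle98,DMRW10}. Mao~\cite{Mao21} found the first truly subcubic algorithm for the unweighted problem, and D\"urr~\cite{Dur23} improved it. Nogler, Polak, Saha, Vassilevska Williams, Xu and Ye~\cite{NPS25} then gave a tight reduction from \TED{} to min-plus product. Together with the converse reduction of Bringmann, Gawrychowski, Mozes and Weimann~\cite{BGMW20}, this makes weighted \TED{} equivalent to All-Pairs Shortest Paths (\APSP). For unit costs it gives the current record of $\Ot(n^{(3+\omega)/2})$. Table~\ref{tab:bounds} lists the relevant bounds.

A separate line of work assumes that the distance is small. The best bounds are $\Oh(nk^2\log n)$~\cite{AJ21,KS25} and $\Oh(n+k^6\log k)$~\cite{KS25}. Neither uses fast matrix multiplication, and the first is slower than the algorithm of~\cite{NPS25} when $k$ is close to $n$.

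\question{Question 1: Can the speed-up from min-plus products be combined with a bound on the distance?}

Much less is known about lower bounds for unit costs. The reductions of~\cite{BGMW20} need very large weights. For the unweighted problem, nothing is known beyond the $n^{2-o(1)}$ bound for \ED{} under the Strong Exponential Time Hypothesis (\textsf{SETH})~\cite{BI18}. Hu, Nogler and Saha~\cite{HNS25} single out the following as a major open problem, and it is listed as open again in~\cite{HKNS26}.

\question{Question 2: Is unweighted \TED{} harder than \ED?}

Finally, the exponent $(3+\omega)/2$ comes from a subroutine, the monotone min-plus product~\cite{CDXZ22}. For large weights we know that min-plus product cannot be avoided. No similar statement is known for small weights.

\question{Question 3: Is \TED{} with small costs equivalent to a structured min-plus product?}

\begin{table}[t]
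\centering\small
\begin{tabular}{lll}
\toprule
\textbf{Work} & \textbf{Setting} & \textbf{Complexity}\\
\midrule
Demaine et al.~\cite{DMRW10} & weighted & $\Oh(nm^2(1+\log(n/m)))$\\
Akmal, Jin~\cite{AJ21} & unweighted & $\Oh(nk^2\log n)$\\
Kociumaka, Shahali~\cite{KS25} & weighted & $\Oh(nk^2\log n)$ and $\Oh(n+k^6\log k)$\\
Nogler et al.~\cite{NPS25} & weighted & $\Ot((n/m)^{1+o(1)}(\TM(m)+m^{2+o(1)}))$\\
Nogler et al.~\cite{NPS25} & unweighted & $n^{1+o(1)}m^{(1+\omega)/2}$\\
\textbf{This work} & weighted & $\Oh((n/w)\,\TM(w)\log^2 n)$\\
\textbf{This work} & unweighted & $\Oh(n\,w^{(1+\omega)/2+o(1)}\log^2 n)$\\
\midrule
Backurs, Indyk~\cite{BI18} & unweighted & no $\Oh(n^{2-\eps})$ under \textsf{SETH}\\
\textbf{This work} & unweighted, unlabeled & no $\Oh(n^{\omega-\eps})$ under Hypothesis~\ref{hyp:clique}\\
\textbf{This work} & unweighted, unlabeled & no combinatorial $\Oh(nm^{2-\eps})$ under Hypothesis~\ref{hyp:comb}\\
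\bottomrule
\end{tabular}
\caption{Bounds for \TED. Here $w=\min(m,k)$, and $\TM(s)$ is the time for an $s\times s$ min-plus product. Weighted bounds that involve $k$ assume normalized costs.}
\label{tab:bounds}
\end{table}

\paragraph{Our Results.}
We answer Questions 1 and 2, and we answer Question 3 for the version of \TED{} that the algorithm of~\cite{NPS25} actually solves. Our algorithm is a deterministic reduction to the following problem.

\defproblem{Min-Plus Product}{Two $s\times s$ matrices $A$ and $B$.}{The matrix with entries $\min_\ell\{A[i,\ell]+B[\ell,j]\}$.}

Let $\TM(s)$ be the time needed for it. An integer matrix is \emph{$\Delta$-bounded-difference} if entries that are adjacent in a row or in a column differ by at most $\Delta$. Let $\TB(s)$ be the time needed when both matrices have this property for a given constant $\Delta$. This is a special case of the monotone product used in~\cite{NPS25}.

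Costs are always non-negative. We call them \emph{normalized} if every insertion and deletion costs at least~$1$, and \emph{bounded} if they are integers at most some constant. As in~\cite{NPS25}, \ATED{} asks for the distance between every subtree of $\bF$ and every subtree of $\bF'$.

\begin{mtheorem}\label{thm:algo}
Let $\bF,\bF'$ be forests with $n\ge m\ge1$ nodes and normalized costs, and let $w=\min\{m,\ 1+\lfloor\ed(\bF,\bF')\rfloor\}$. Then $\ed(\bF,\bF')$ can be computed in time
\[
\Oh\big((n/w)\cdot\TM(w)\cdot\log^2 n\big).
\]
For arbitrary costs, \ATED{} can be solved within the same bound with $w=m$. If the costs are bounded, $\TM$ can be replaced by $\TB$ in both statements.
\end{mtheorem}

The case $w=m$ gives the weighted theorem of~\cite{NPS25}, with its subpolynomial overheads replaced by logarithmic ones. Any algorithm for min-plus product can be plugged in, including the recent truly subcubic one of Alman and Vassilevska Williams~\cite{AV26}. For unit costs we use $\TB(s)\le s^{(3+\omega)/2+o(1)}$~\cite{CDXZ22,JPSX26}.

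\begin{corollary}\label{cor:unweighted}
Unweighted \TED{} can be solved deterministically in time $\Oh(n\,w^{(1+\omega)/2+o(1)}\log^2 n)$, where $w=\min(m,k+1)$.
\end{corollary}

With the recent bound $\omega\le 9/4$~\cite{Ope26}, the exponent of $w$ is at most $13/8$. Corollary~\ref{cor:unweighted} is then polynomially faster than all earlier algorithms whenever $n^{8/35+\eps}\le k\le n^{1-\eps}$. For instance, at $k=\sqrt n$ the time drops from $\Ot(n^2)$ to $\Oh(n^{1.813})$.

Our lower bounds rest on two standard hypotheses (see~\cite{ABV15}). As usual, \emph{combinatorial} is an informal term for algorithms that avoid fast matrix multiplication. Our reduction is combinatorial in this sense.

\begin{hypothesis}[Clique]\label{hyp:clique}
For all constants $r\ge3$ and $\eps>0$, no algorithm detects an $r$-clique in a $d$-vertex graph in time $\Oh(d^{\omega r/3-\eps})$.
\end{hypothesis}

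\begin{hypothesis}[Combinatorial Clique]\label{hyp:comb}
For all constants $r\ge3$ and $\eps>0$, no combinatorial algorithm detects an $r$-clique in a $d$-vertex graph in time $\Oh(d^{r-\eps})$.
\end{hypothesis}

\begin{mtheorem}\label{thm:clique}
Let $\eps>0$. The following hold for unweighted \TED, even on trees in which all nodes have the same label.
\begin{enumerate}[label=(\roman*),nosep]
\item Under Hypothesis~\ref{hyp:clique}, no algorithm runs in time $\Oh(n^{\omega-\eps})$.
\item Under Hypothesis~\ref{hyp:comb}, for every fixed $\gamma\ge1$, no combinatorial algorithm runs in time $\Oh(nm^{2-\eps})$ on instances with $n=\Theta(m^\gamma)$.
\end{enumerate}
\end{mtheorem}

Part (ii) matches the algorithm of~\cite{DMRW10} for every polynomial relation between the two sizes. It shows that the fast matrix multiplication in~\cite{Mao21,Dur23,NPS25} is necessary. Part (i) separates unweighted \TED{} from \ED{} for all algorithms, unless $\omega=2$. Since $k\le 2n$, it also rules out time $\Ot(n+k^{\omega-\eps})$, whereas strings admit time $\Oh(n+k^2)$~\cite{LV88}.

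Our last result is a small-cost analogue of the equivalence between \TED{} and \APSP.

\begin{mtheorem}\label{thm:equiv}
For every real $\tau\ge2$, the following are equivalent.
\begin{enumerate}[label=(\alph*),nosep]
\item For every constant $\Delta$, the min-plus product of two $n\times n$ $\Delta$-bounded-difference matrices can be computed in time $n^{\tau+o(1)}$.
\item For every constant $W$, \ATED{} on $n$-node trees, with a table of costs in $\{0,\dots,W\}$ given as part of the input, can be solved in time $n^{\tau+o(1)}$.
\end{enumerate}
\end{mtheorem}

\paragraph{What remains open.}
We do not determine the exponent of unweighted \TED. When $m$ and $k$ are both $\Theta(n)$, our running time is still $n^{(3+\omega)/2+o(1)}$, and our lower bound is $n^{\omega-o(1)}$. Main Theorem~\ref{thm:equiv} shows that an improvement which extends to bounded costs and to all subtrees would also improve bounded-difference min-plus product. It does not exclude an improvement that is specific to unit costs.

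\paragraph{Prior attempts at a lower bound.}
Encoding a $3q$-clique as a triangle among $q$-cliques goes back to Ne\v{s}et\v{r}il and Poljak~\cite{NP85}. Abboud, Backurs and Vassilevska Williams~\cite{ABV15} used this idea to prove hardness of parsing and RNA folding. For \TED, the reductions of~\cite{BGMW20} select a triangle by using large weights to control which nodes are matched. With unit costs, Hu, Nogler and Saha~\cite{HNS25} select two of the three cliques and supply the third by updates, which gives a combinatorial lower bound for \emph{dynamic} \TED. Our contribution is a way to select all three cliques in one static instance, without weights or labels.

\paragraph{Other related works.}
Our algorithm works on the forest alignment graph, which is central to~\cite{NPS25}, and uses the bi-order notation of~\cite{Mao21}. Passing already computed distances into a recursive call is an idea of Valiant's parser~\cite{Val75} that also drives the spine algorithm of~\cite{NPS25}. Restricting an alignment to a band is classical~\cite{Ukk85,Tou05,AJ21}. Our clusters are a variant of those in top trees~\cite{AHLT05}, and related decompositions are used for \TED{} in~\cite{Mao21,DGH23,HKNS26}. Allowing backward moves at a penalty is a known device for string alignment graphs; see, e.g.,~\cite{CKW23}.

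\section{Technical Overview}

\subsection{One recursion for all of \TED}

Write both forests as strings of parentheses. A solution is then a monotone path in a grid, and matching two nodes is a \emph{jump} from their opening to their closing parentheses. The weight of a jump is itself a longest-path length in the same graph, and it depends only on jumps nested inside it.

The algorithm of~\cite{NPS25} resolves this self-reference in three layers, which deal with forests, spines and general trees. We use a single recursion. We cut both forests into clusters whose parentheses form at most two intervals. A pair of clusters then occupies a constant number of rectangles, and it meets the rest of the graph along a constant number of segments. We visit the pairs so that descendants come first. Each call receives the distances \emph{outside} its region and returns the distances \emph{inside} it. When the recursion reaches a single pair of nodes, the weight of its jump is an entry of the table it has received.

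Two more ideas give Main Theorem~\ref{thm:algo}. First, a column of the band has only $\Oh(w)$ points, so we cut only the larger forest until its clusters have size $w$. Each such cluster interacts with $\Oh(w)$ nodes of the other forest, and we decompose those nodes separately for each cluster. Second, distances in a part of the graph need not have bounded differences, since moving an endpoint by one can lose a long jump. We therefore allow backward moves at a fixed penalty. This makes every table Lipschitz, and we prove that it never overestimates a true similarity.

\subsection{Selecting three cliques without weights}

Call a path on two nodes a \emph{stick}. Our first forest is a long row of sticks. The second is a shorter row, divided into three \emph{channels} by four heaps of single leaves. A stick gains $2$ when it is matched to a stick and $1$ when it is matched to a leaf. Hence the shift between the rows can be chosen freely at a heap, but changing it inside a channel leaves sticks unmatched. The three shifts select three cliques.

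To compare two shifts we add \emph{arcs}, which are nodes that span an interval of sticks. Two arcs can be matched at no loss only if their endpoints agree with the shifts at both ends. We use a fan of arcs in the first forest that share an endpoint in one channel, and a fan in the second forest that share an endpoint in the other channel. Each pair of shifts then picks at most one arc from each fan, and we gain $1$ if both arcs are present. With one pair of fans per graph vertex, the total gain is the size of a set intersection. Arcs may not cross, but the three pairs of channels can be joined without crossings, as in Figure~\ref{fig:slots}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:algo} proves Main Theorem~\ref{thm:algo}, Section~\ref{sec:clique} proves Main Theorem~\ref{thm:clique}, and Section~\ref{sec:equiv} proves Main Theorem~\ref{thm:equiv}. Section~\ref{sec:clique} can be read independently of the other two.

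\section{Preliminaries}\label{sec:prelim}

\paragraph{Set notation.}
We write $[i\dd j]=\{i,\dots,j\}$ and $x^+=\max(x,0)$.

\paragraph{Bi-order traversal.}
Traverse a forest $\bF$ depth-first, from left to right. Write an \emph{opening token} on entering a node and a \emph{closing token} on leaving it. The tokens are numbered $1,\dots,2|\bF|$, and \emph{position} $x\in[0\dd2|\bF|]$ is the place after the first $x$ tokens. For a node $v$, let $\lf(v)$ be the position before its opening token and $\rt(v)$ the position after its closing token. Let $\bF[x\dd y)$ be the forest induced by the nodes $v$ with $x\le\lf(v)$ and $\rt(v)\le y$; it is empty if $y\le x$. We write $\sub(v)$ for the subtree of $v$ and $\sub^\circ(v)$ for that subtree without~$v$.

\paragraph{Mappings and similarity.}
A \emph{mapping} is a set of pairs $(v,v')\in\bF\times\bF'$ that uses no node twice and has the following property. If we match the opening tokens of each pair, and also the closing tokens, then the resulting matching of tokens preserves order. Equivalently, a mapping preserves ancestry and left-to-right order.

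Let $\delta(v,\epsilon)$, $\delta(\epsilon,v')$ and $\delta(v,v')$ be the costs of deletion, insertion and relabeling. The \emph{gain} of a pair is $\eta(v,v')=\delta(v,\epsilon)+\delta(\epsilon,v')-\delta(v,v')$. The \emph{similarity} $\simi(\bF,\bF')$ is the largest total gain of a mapping. As in~\cite{Mao21,NPS25}, we use Tai's formulation~\cite{Tai79} of the distance:
\[
\ed(\bF,\bF')=\sum_{v\in\bF}\delta(v,\epsilon)+\sum_{v'\in\bF'}\delta(\epsilon,v')-\simi(\bF,\bF').
\]
For unlabeled forests and unit costs this reads $\ed(\bF,\bF')=|\bF|+|\bF'|-2\mu(\bF,\bF')$, where $\mu(\bF,\bF')$ is the largest size of a mapping. We assume that looking up, adding and comparing costs takes constant time.

\subsection{Min-plus products and structured instances}

Negating all entries turns min-plus products into max-plus products. We use the latter and denote them by $\star$. We take $\TM$ and $\TB$ to be upper bounds $\sT$ for which $\sT(s)/s^2$ is non-decreasing and $\sT(2s)=\Oh(\sT(s))$.

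\begin{theorem}[\cite{CDXZ22}; deterministic version in \cite{JPSX26}]\label{thm:mono}
Let $A$ and $B$ be $s\times s$ integer matrices such that the rows of $B$ are non-decreasing and its entries lie in $[1\dd\Oh(s)]$. Their min-plus product can be computed in time $s^{(3+\omega)/2+o(1)}$.
\end{theorem}

If $B$ is $\Delta$-bounded-difference, we meet these conditions by adding $\Delta j$ to column $j$ and a suitable constant to all entries. Both shifts are easy to undo in the product. Hence $\TB(s)\le s^{(3+\omega)/2+o(1)}$, and Corollary~\ref{cor:unweighted} follows from Main Theorem~\ref{thm:algo}.

\section{Reduction from Tree Edit Distance to Min-Plus Product}\label{sec:algo}

In this section we prove Main Theorem~\ref{thm:algo}. We first add a new root to each forest; the new roots have gain $0$ with every node. We keep the names $\bF,\bF'$ for the resulting trees. We write $\sT$ for $\TB$ if the costs are bounded, and for $\TM$ otherwise. Let
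\[
\lambda=\max_v\delta(v,\epsilon)+\max_{v'}\delta(\epsilon,v').
\]
Every gain is at most $\lambda$, and $\lambda$ is a constant when the costs are bounded.

\subsection{The alignment graph}

A \emph{point} $(x,x')$ consists of a position of $\bF$ and a position of $\bF'$. A \emph{cell} $(t,t')$ consists of a token of each tree. We draw it as the unit square with opposite corners $(t-1,t'-1)$ and $(t,t')$. The cell is \emph{owned} by the pair of nodes to which its tokens belong, so every pair owns four cells. We declare some cells \emph{live}, in one of two ways.
\begin{itemize}[nosep]
\item In the \emph{full case}, all cells are live, and we put $w=m$.
\item In the \emph{band case}, we are given an integer $w$ with $\max(1,n-m)\le w<m$. A cell $(t,t')$ is live if $|t-t'|\le2w+1$.
\end{itemize}
Let $I$ be a non-empty interval of tokens of $\bF$. In both cases, the tokens of $\bF'$ that form a live cell with some token of $I$ make up a non-empty interval of length $\Oh(|I|+w)$. We call it the \emph{window} of $I$.

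Put $\lf(v,v')=(\lf(v),\lf(v'))$, $\rt(v,v')=(\rt(v),\rt(v'))$ and $\one=(1,1)$. A pair $(v,v')$ is \emph{active} if the cell of its opening tokens and the cell of its closing tokens are both live. A pair $(u,u')$ is \emph{below} $(v,v')$ if $u\in\sub^\circ(v)$ and $u'\in\sub^\circ(v')$.

\begin{definition}
The \emph{alignment graph} is the following acyclic multigraph on the points.
\begin{itemize}[nosep]
\item Each live cell contributes its four sides as edges of weight $0$, directed toward the larger coordinate. These edges are owned by the owner of the cell.
\item Each active pair $(v,v')$ owns a \emph{jump} from $\lf(v,v')$ to $\rt(v,v')$ of weight $\eta(v,v')+d(v,v')$. Here $d(v,v')$ is the largest weight of a path from $\lf(v,v')+\one$ to $\rt(v,v')-\one$, or $-\infty$ if there is no such path.
\end{itemize}
\end{definition}

A path in the definition of $d(v,v')$ stays in the rectangle spanned by its endpoints. Hence it uses no edge owned by $(v,v')$, and all its jumps are owned by pairs below $(v,v')$. In particular, the weights are well defined.

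\begin{lemma}\label{lem:complete}
In the full case, $d(v,v')\ge\simi(\sub^\circ(v),\sub^\circ(v'))$ for every pair $(v,v')$. In the band case, the same holds for the pair of roots, provided that the costs are normalized and the distance is at most $w$.
\end{lemma}

\begin{proof}
Take an optimal mapping of $\sub^\circ(v)$ and $\sub^\circ(v')$, and add the pair $(v,v')$. Walk from $\lf(v,v')$ to $\rt(v,v')$, crossing the cells of matched tokens diagonally and joining them by horizontal and vertical unit steps. In the band case, at most $w$ nodes are unmatched, so there are at most $2w$ unit steps. Every point of the walk then satisfies $|x-x'|\le2w$. Thus, in both cases, all crossed cells are live and every unit step is a side of a live cell.

Let $(u,u')$ be a pair of the mapping, and consider the part of the walk from $\lf(u,u')+\one$ to $\rt(u,u')-\one$. For each outermost pair of the mapping below $(u,u')$, replace the corresponding stretch by the jump of that pair. This gives a path of the graph. By induction on $|\sub(u)|$, it follows that $d(u,u')$ is at least the total gain of the pairs of the mapping below $(u,u')$.
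\end{proof}

The rest of the section establishes the following proposition.

\begin{proposition}\label{prop:main}
In time $\Oh((n/w)\,\sT(w)\log^2n)$ we can compute, for every active pair $(v,v')$, a number $S(v,v')$ with
\begin{equation}\label{eq:sandwich}
d(v,v')\le S(v,v')\le\simi(\sub^\circ(v),\sub^\circ(v')).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Main Theorem~\ref{thm:algo}]
In the full case, Lemma~\ref{lem:complete} gives $S(v,v')=\simi(\sub^\circ(v),\sub^\circ(v'))$ for all pairs. Put $J(v,v')=\eta(v,v')+S(v,v')$. A mapping of $\sub(v)$ and $\sub(v')$ uses $v$, or uses $v'$, or uses neither. Therefore
\[
\simi(\sub(v),\sub(v'))=\max\Big\{\max_{u'\in\sub(v')}J(v,u'),\ \max_{u\in\sub(v)}J(u,v'),\ S(v,v')\Big\}.
\]
All these maxima can be computed bottom-up in $\Oh(nm)$ time. This solves \ATED, and the pair of roots gives $\ed(\bF,\bF')$.

For normalized costs the distance $k$ is at least $n-m$. Run the band case with $w=\max(1,n-m)$, and keep doubling $w$. The pair of roots is active, and its value $S$ yields an upper bound on $k$ that is exact if $k\le w$. Stop as soon as this bound is at most $w$, since it is then exact. If $w$ reaches $m$, run the full case instead. Every unsuccessful run has $w<k$, so the last run has $w=\Oh(\min(m,k+1))$. Since $\sT(s)/s^2$ is non-decreasing, the running times grow at least geometrically, and the last run dominates.
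\end{proof}

\subsection{A decomposition scheme for the alignment graph}

A \emph{region} is a set $R$ of node pairs. It owns the cells and edges of its pairs. Its \emph{boundary} $\partial R$ is the set of points incident both to an edge owned by $R$ and to an edge not owned by $R$. Such a point is a corner of a live cell owned by $R$ and of a live cell not owned by $R$. A \emph{frame of size $s$} is a list of $\Oh(s)$ points that consists of $\Oh(1)$ horizontal or vertical segments of the grid.

\begin{lemma}\label{lem:hierarchy}
In time $\Oh(nw+n\log n)$ we can construct an ordered tree of regions with root $\bF\times\bF'$ and the following properties.
\begin{enumerate}[label=(H\arabic*),nosep]
\item An internal region has at most $49$ children. They are disjoint subsets of it and together own all its edges. Every leaf is a single pair.
\item If two pairs are leaves and one is below the other, then the lower pair comes first.
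\item Every region $R$ has a frame $X(R)\supseteq\partial R$. The frame of a leaf contains all corners of its four cells.
\item Every internal region $R$ has a scale $s_R=\Oh(w)$ such that its frame and the frames of its children have size $s_R$. Moreover, $\sum_R\sT(s_R)=\Oh((n/w)\,\sT(w)\log n)$.
\end{enumerate}
\end{lemma}

We defer the proof to Section~\ref{sec:hierarchy}.

\subsection{Patching together subproblems}

For points $p=(x,x')$ and $q=(y,y')$, define
\begin{align*}
D(p,q)&=-\lambda\,(x-y)^+-\lambda\,(x'-y')^+,\\
\Phi(p,q)&=\simi(\bF[x\dd y),\bF'[x'\dd y'))+D(p,q).
\end{align*}
Thus $D\le\Phi$. If $p\le q$ in both coordinates, then $D(p,q)=0$ and $\Phi(p,q)$ is an ordinary similarity.

\begin{lemma}\label{lem:phi}
For all points $p,q,r$ we have $\Phi(p,q)+\Phi(q,r)\le\Phi(p,r)$.
\end{lemma}

\begin{proof}
Let $p=(x,x')$, $q=(y,y')$ and $r=(z,z')$. Take optimal mappings for the similarities in $\Phi(p,q)$ and $\Phi(q,r)$. The tokens of the first lie before $q$ and those of the second lie after $q$, so their union is a mapping. Discard every pair $(v,v')$ with $v\notin\bF[x\dd z)$ or $v'\notin\bF'[x'\dd z')$.

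A node of $\bF[x\dd y)$ outside $\bF[x\dd z)$ has a token $t$ with $\max(x,z)<t\le y$. A node of $\bF[y\dd z)$ outside $\bF[x\dd z)$ has a token $t$ with $y<t\le\min(x,z)$. So the number of pairs discarded because of $\bF$ is at most
\[
(y-\max(x,z))^++(\min(x,z)-y)^+\ \le\ (x-y)^++(y-z)^+-(x-z)^+.
\]
Indeed, the two sides are equal if $y\ge\max(x,z)$ or $y\le\min(x,z)$. Otherwise the left side is $0$ and the right side is non-negative. The same bound holds for $\bF'$. Each discarded pair has gain at most $\lambda$, so we lose at most $D(p,r)-D(p,q)-D(q,r)$ in total. This is the claimed inequality.
\end{proof}

\begin{definition}
A \emph{table} on a frame $X$ is a matrix $A$ indexed by $X\times X$ such that $D\le A\le\Phi$ entrywise, and $A[p,q]$ is $\lambda$-Lipschitz in each of $p$ and $q$ for the $\ell_1$-distance. The table \emph{covers} a path from $p\in X$ to $q\in X$ if $A[p,q]$ is at least the weight of the path.
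\end{definition}

The matrix $D$ is a table on every frame, and it covers every path without jumps. Tables remain tables when restricted to a smaller frame.

\begin{lemma}[Merging]\label{lem:merge}
Let $X$ be a frame of size $s$, and let $\Oh(1)$ tables on frames contained in $X$ be given. In time $\Oh(\sT(s)\log(2s))$ we can compute a table on $X$ that covers every path of the following kind. The path is a concatenation of subpaths with endpoints in $X$, and each subpath has no jumps or is covered by one of the given tables.
\end{lemma}

\begin{proof}
Extend each given table $A$ on a frame $Y$ to the matrix $D[X,Y]\star A\star D[Y,X]$. This matrix is at least $A$ on $Y\times Y$. It is $\lambda$-Lipschitz, and it is at most $\Phi$ by Lemma~\ref{lem:phi}. Hence the entrywise maximum $B$ of $D$ and all extended matrices is a table on $X$, and it covers each of the subpaths.

The diagonal of a table is zero. Therefore the $\star$-square of a table is at least that table, and by Lemma~\ref{lem:phi} it is again a table. Square $B$ repeatedly, $\lceil\log_2|X|\rceil$ times. A path visits each point at most once, so it has fewer than $|X|$ non-empty subpaths, and the result covers it.

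To compute a product, cut the frames into $\Oh(1)$ segments of at most $s$ points each. This gives $\Oh(1)$ products of blocks, which we pad to size $s\times s$ by repeating the last row and column. All factors are $\lambda$-Lipschitz, so adjacent entries of a block differ by at most $\lambda$. For bounded costs the blocks are thus integer matrices with bounded differences.
\end{proof}

We can now state the algorithm. The procedure $\textsc{Solve}(R,\Out)$ takes a region of the tree from Lemma~\ref{lem:hierarchy} and a table $\Out$ on $X(R)$. It returns a table on $X(R)$.

\medskip\noindent\fbox{\begin{minipage}{.97\linewidth}
\textbf{Procedure} $\textsc{Solve}(R,\Out)$
\begin{enumerate}[nosep]
\item Suppose that $R$ is a leaf $(v,v')$. If the pair is not active, return $D$. Otherwise record
\[S(v,v')=\Out[\lf(v,v')+\one,\ \rt(v,v')-\one]\]
and return the matrix
\[\In[p,q]=\max\{D(p,q),\ D(p,\lf(v,v'))+\eta(v,v')+S(v,v')+D(\rt(v,v'),q)\}.\]
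\item Otherwise let $R_1,\dots,R_t$ be the children of $R$, in order. All merges below use the frame formed by $X(R),X(R_1),\dots,X(R_t)$.
\item For $i=1,\dots,t$: merge $\Out,\In_1,\dots,\In_{i-1}$, restrict the result to $X(R_i)$ to get $\Out_i$, and set $\In_i=\textsc{Solve}(R_i,\Out_i)$.
\item Merge $\In_1,\dots,\In_t$ and return the restriction to $X(R)$.
\end{enumerate}
\end{minipage}}\medskip

Consider a path with both endpoints in $\partial R$. It is an \emph{inner path} of $R$ if all its edges are owned by $R$. It is an \emph{outer path} of $R$ if none of its edges is owned by $R$ and each of its jumps is owned by a leaf that comes before all leaves under $R$.

\begin{lemma}\label{lem:solve}
Suppose that the table $\Out$ covers all outer paths of $R$. Then $\textsc{Solve}(R,\Out)$ returns a table that covers all inner paths of $R$, and all values it records satisfy~\eqref{eq:sandwich}.
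\end{lemma}

\begin{proof}
We use induction on the height of $R$. Let $R$ be a leaf $(v,v')$. If the pair is not active, inner paths have no jumps and there is nothing to prove. Otherwise put $a=\lf(v,v')+\one$ and $b=\rt(v,v')-\one$. We have $S(v,v')\le\Phi(a,b)$, which is the upper bound in~\eqref{eq:sandwich}.

For the lower bound, consider a path from $a$ to $b$. If it is empty, then $S(v,v')=0$ equals its weight. If not, it uses no edge of $R$, while $a$ and $b$ are corners of live cells of $R$. Hence $a,b\in\partial R$. Its jumps are owned by pairs below $(v,v')$, so by (H2) it is an outer path, and $\Out$ covers it. Thus $S(v,v')\ge d(v,v')$.

By the upper bound, $\eta(v,v')+S(v,v')\le\Phi(\lf(v,v'),\rt(v,v'))$. So Lemma~\ref{lem:phi} shows that $\In$ is a table. An inner path uses the jump of $(v,v')$ at most once and has no other jump, so $\In$ covers it.

Now let $R$ be internal, and let $R_0$ be its complement. Note that $\partial R_0=\partial R$. Suppose that the calls for $R_1,\dots,R_{i-1}$ behaved as claimed, and take a non-empty outer path of $R_i$. Cut it into maximal subpaths whose edges are owned by a single region $R_j$; here $j\ne i$. Each endpoint of such a subpath is also incident to an edge not owned by $R_j$. That edge is the neighboring edge of the path or, at an end of the whole path, an edge of $R_i$. So both endpoints lie in $\partial R_j$. There are three cases.
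\begin{itemize}[nosep]
\item If $j=0$, the subpath is an outer path of $R$, and $\Out$ covers it.
\item If $0<j<i$, it is an inner path of $R_j$, and $\In_j$ covers it.
\item If $j>i$, it has no jumps.
\end{itemize}
By Lemma~\ref{lem:merge}, $\Out_i$ covers the path. The induction hypothesis therefore applies to the call for $R_i$.

Finally, cut an inner path of $R$ in the same way. Its two ends are incident to edges of $R_0$, so each subpath is an inner path of some child. Hence the last merge covers it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The root region has empty boundary, so we call $\textsc{Solve}$ on it with $\Out=D$. By (H1), every active pair is a leaf, and Lemma~\ref{lem:solve} gives~\eqref{eq:sandwich}. A leaf takes constant time, and an internal region $R$ performs $\Oh(1)$ merges on a frame of size $s_R$. The time bound follows from Lemma~\ref{lem:merge} and (H4).
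\end{proof}

\subsection{Constructing the decomposition}\label{sec:hierarchy}

A \emph{run} in a forest is a possibly empty sequence of consecutive siblings, or of consecutive roots, together with all their descendants. The tokens of a run form an interval. A \emph{cluster} is a non-empty set of the form $Y\setminus Y'$, where $Y'\subseteq Y$ are runs. We call $Y'$ its \emph{hole}. The tokens of a cluster form at most two intervals.

\begin{lemma}\label{lem:split}
A cluster $U$ with $|U|\ge2$ can be split, in time $\Oh(|U|)$, into at most seven clusters $U_1,U_2,\dots$ of size at most $|U|/2$ each. Moreover, if a node of $U_i$ is a descendant of a node of $U_j$, then $i\le j$.
\end{lemma}

\begin{proof}
Take the forest induced by $U$ and add a dummy root $\rho$. Put a dummy leaf $\ast$ in place of the hole, or anywhere if the hole is empty. If $Y'\subseteq Y$ are runs below $\rho$ in this tree and $\ast\notin Y\setminus Y'$, then $Y\setminus Y'$ is empty or a cluster of the original forest. All parts below have this form, and we drop the empty ones.

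Let $z$ be a lowest node whose subtree contains more than $|U|/2$ nodes of $U$. Divide the subtrees of the children of $z$ into three runs: the longest prefix with at most $|U|/2$ nodes of $U$, the next subtree, and the rest. Each run has at most $|U|/2$ nodes of $U$. These runs, with $\ast$ removed, are the first three parts. If $z=\rho$, we are done. Otherwise the next part is $\{z\}$, and fewer than $|U|/2$ nodes remain.

If $\ast\in\sub(z)$, the remaining nodes form the last part, whose hole is $\sub(z)$. If not, let $y$ be the lowest common ancestor of $z$ and $\ast$. Divide the subtrees of the children of $y$ into two runs $Y_1\ni z$ and $Y_2\ni\ast$. The last parts are $Y_1\setminus\sub(z)$, then $Y_2\setminus\{\ast\}$, and then $U\setminus(Y_1\cup Y_2)$. In the stated order, no node comes before one of its descendants.
\end{proof}

For $s\ge1$, let $\cC_s(U)$ be the partition obtained from $U$ by splitting clusters of size greater than $s$ as long as there are any. The split clusters with sizes in $(2^is,2^{i+1}s]$ are pairwise disjoint, so there are at most $|U|/(2^is)$ of them. Summing over $i\ge0$, there are at most $2|U|/s$ splits, and
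\begin{equation}\label{eq:count}
|\cC_s(U)|\le1+12|U|/s.
\end{equation}
For $s\ge2$, we get $\cC_{s/2}(U)$ from $\cC_s(U)$ by splitting each cluster at most once.

\begin{proof}[Proof of Lemma~\ref{lem:hierarchy}]
The tree has an upper part and a lower part.

\emph{Upper part.} The regions have the form $U\times\bF'$ for clusters $U$ of $\bF$, starting with $U=\bF$. If $|U|>w$, the children are the regions $U_i\times\bF'$ given by Lemma~\ref{lem:split}, in order. A boundary point is a corner of two live cells, exactly one of which has its first token in $U$. So its first coordinate is one of the at most four end positions of the intervals of $U$. For each such position, the corners of live cells form a vertical segment of $\Oh(w)$ points. These segments form the frame. There are $\Oh(n/w)$ regions in the upper part, and we give them scale $w$.

\emph{Lower part.} Let $U\in\cC_w(\bF)$. The intervals of $U$ have at most two windows, of total length $\Oh(w)$. Let $\bH$ be the forest induced by the nodes of $\bF'$ that have a token in one of these windows. Then $|\bH|=\Oh(w)$. Pairs in $U\times(\bF'\setminus\bH)$ own no live cell, so we let $U\times\bH$ be the only child of $U\times\bF'$.

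Let $s_0=\Oh(w)$ be the least power of two that is at least $|U|$ and $|\bH|$. For $s=s_0,s_0/2,\dots,1$, the regions of scale $s$ are the sets $V\times V'$ with $V\in\cC_s(U)$ and $V'\in\cC_s(\bH)$. The clusters $V'$ are taken in the forest $\bH$. The children of $V\times V'$ are the at most $49$ regions $V_i\times V'_j$ of the next scale that it contains, in lexicographic order of $(i,j)$. Regions of scale $1$ are single pairs, and their frames consist of the corners of their cells.

We now define the frame of a region $V\times V'$ of scale $s>1$. All tokens in a window belong to $\bH$, so a window is an interval of the token sequences of both $\bF'$ and $\bH$. Hence the tokens of $V'$ that lie in the windows form at most four intervals of $\bF'$. Together with the intervals of $V$, they give at most eight rectangles of cells, with sides at most $2s$. The region owns every cell of these rectangles, and it owns no live cell outside them. So each boundary point lies on the border of one of the rectangles. These borders form a frame of size $s$.

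\emph{The properties.} We have verified (H1) and (H3). For (H2), consider the region at which the two pairs part ways. By Lemma~\ref{lem:split}, the lower pair goes to a child whose index, or each of whose two indices, is no larger. So that child comes first.

For (H4), fix $U\in\cC_w(\bF)$. By~\eqref{eq:count}, there are $\Oh((w/s)^2)$ regions of scale $s$ under $U\times\bF'$, and $(w/s)^2\,\sT(s)=\Oh(\sT(w))$. There are $\Oh(\log n)$ scales and $\Oh(n/w)$ choices of $U$, which gives the bound on the sum. Splitting clusters and constructing the forests $\bH$ takes $\Oh(n\log n)$ time in total, and listing all regions with their frames takes $\Oh(nw)$ time.
\end{proof}

\section{Reduction from Clique Detection to Unweighted Tree Edit Distance}\label{sec:clique}

In this section we prove Main Theorem~\ref{thm:clique}. All forests are unlabeled, so we work with $\mu$, the largest size of a mapping. The main step is the following lemma. In it, and in its proof, the subscript $c+1$ is taken modulo~$3$.

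\begin{lemma}\label{lem:gadget}
Let $A_x,B_x\subseteq[1\dd d]$ for $x\in[0\dd N-1]$. In time $\Oh(Nd^2)$ we can construct forests $\bT,\bT'$ of size $\Theta(Nd^2)$ such that
\[
\mu(\bT,\bT')=\mu_0+\max_{x_0,x_1,x_2}\ \sum_{c=0}^{2}\big|A_{x_c}\cap B_{x_{c+1}}\big|.
\]
The number $\mu_0$ depends only on $N$ and $d$, and $\bT'$ does not depend on the sets $A_x$.
\end{lemma}

\subsection{The construction}

Set
\[
M=3d+1,\quad P=NM,\quad Z=20P,\quad H'=12dZ,\quad H=H'+3P,\quad \mu_0=H+H'.
\]
A \emph{stick} is a tree with two nodes. We start $\bT$ as a row of $H$ sticks and $\bT'$ as a row of $H'$ sticks. \emph{Gap} $g$ of a row is the place after its first $g$ sticks.

\paragraph{Heaps and channels.}
At each of the gaps $0$, $4dZ$, $8dZ$ and $12dZ$ of $\bT'$, insert a \emph{heap} of $2P$ single nodes, which we call \emph{singletons}. The stretches between consecutive heaps are \emph{channels} $0$, $1$ and $2$. For $i\in[1\dd6d]$, \emph{slot} $i$ is the number $(2i-1)Z$. Each channel contains $2d$ slots. Slots are at distance at least $2Z$ from each other and at least $Z$ from the heaps.

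\paragraph{Links.}
For $c\in\{0,1,2\}$ and $e\in[1\dd d]$, put $c'=(c+1)\bmod3$. \emph{Link} $(c,e)$ joins the $e$-th slot from the right in channel $c$, its \emph{tail}, to the $e$-th slot from the left in channel $c'$, its \emph{head}. Every slot belongs to exactly one link, and no two links cross (Figure~\ref{fig:slots}).

\begin{figure}[t]
\centering
\begin{tikzpicture}[xscale=0.55,yscale=0.55]
\draw[thick] (0,0)--(24,0);
\foreach \x in {1,3,...,23} \fill (\x,0) circle (0.14);
\foreach \x in {0,8,16,24} \filldraw[fill=gray!40] (\x-0.3,-0.3) rectangle (\x+0.3,0.3);
\foreach \a/\b/\h in {7/9/1.2,5/11/2.2,15/17/1.2,13/19/2.2,3/21/4.6,1/23/5.8}
  \draw (\a,0) .. controls (\a,\h) and (\b,\h) .. (\b,0);
\node at (4,-1) {channel $0$};
\node at (12,-1) {channel $1$};
\node at (20,-1) {channel $2$};
\end{tikzpicture}
\caption{Heaps (squares), slots (dots) and links (curves) for $d=2$. Each link carries one fan of arcs in $\bT$ and one in $\bT'$.}
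\label{fig:slots}
\end{figure}

\paragraph{Arcs.}
An \emph{arc} between two gaps is a new node with its opening token in the left gap and its closing token in the right gap. Let link $(c,e)$ have tail $g$ and head $h$.
\begin{itemize}[nosep]
\item For each $x$ with $e\in A_x$, add to $\bT$ an arc of \emph{index} $x$ between the gaps $g+cP+xM$ and $h+c'P$.
\item For each $y$ with $e\in B_y$, add to $\bT'$ an arc of \emph{index} $y$ between the gaps $g$ and $h-yM$.
\end{itemize}
The two tokens of an arc \emph{belong to} the tail and the head, respectively. In $\bT$, a token that belongs to a slot $g$ lies in a gap in $[g,g+3P)$. In $\bT'$, it lies in a gap in $(g-P,g]$. So arcs of different links do not cross, and no arc ends at a heap. Within one forest, the arcs of one link share one gap and have distinct other gaps, so they are nested. We order the tokens in the shared gap accordingly. Thus $\bT$ and $\bT'$ are well-defined forests of size $\Theta(dP)=\Theta(Nd^2)$.

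The \emph{location} of a token is the number of sticks that lie entirely before it. The \emph{shift} of a token of $\bT$ and a token of $\bT'$ is the first location minus the second. If we match the arc of index $x$ in $\bT$ with the arc of index $y$ in $\bT'$, both of link $(c,e)$, then
\begin{equation}\label{eq:shift}
\text{the shift is } cP+xM \text{ at the tail and } c'P+yM \text{ at the head.}
\end{equation}

\subsection{Proof of Lemma~\ref{lem:gadget}}

We first show that $\mu(\bT,\bT')$ is at least the claimed value. Fix $x_0,x_1,x_2$ and put $o_c=cP+x_cM$. If the $j$-th stick of $\bT'$ lies in channel $c$, match both its nodes with those of the $(j+o_c)$-th stick of $\bT$. This leaves four groups of consecutive sticks in $\bT$, of sizes $o_0$, $o_1-o_0$, $o_2-o_1$ and $3P-o_2$. Each size lies in $[0\dd2P]$. Match one node of each of these $3P$ sticks with a singleton of the corresponding heap, in order. So far we have $2H'+3P=\mu_0$ pairs.

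For each $c$ and each $e\in A_{x_c}\cap B_{x_{c+1}}$, match the arcs of link $(c,e)$ that have index $x_c$ in $\bT$ and $x_{c+1}$ in $\bT'$. By~\eqref{eq:shift}, their tokens lie in corresponding gaps between matched sticks, and no gap contains two matched arc tokens. So the order of tokens is preserved, and we have a mapping of the required size.

For the converse, let $\cM$ be a largest mapping. We have just seen that $|\cM|\ge H+H'$. Call a stick of $\bT$ and a stick of $\bT'$ \emph{partners} if $\cM$ matches a node of one with a node of the other. The two nodes of a stick are related by ancestry, and nodes of different sticks are not. Hence every stick has at most one partner. Let $p$ be the number of pairs of partners.

\begin{claim}\label{claim:band}
Any two tokens matched by $\cM$ have a shift of absolute value at most $11P$.
\end{claim}

\begin{proof}
The two forests have at most $6dN+8P\le10P$ arcs and singletons in total. A pair of $\cM$ that contains none of them joins two partners. So $H+H'\le|\cM|\le2p+10P$.

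Let the matched tokens have locations $g$ and $g'$. Suppose that the $j$-th stick of $\bT$ and the $j'$-th stick of $\bT'$ are partners. Since $\cM$ preserves the order of tokens, either $j\le g+1$ and $j'\le g'+1$, or $j\ge g+1$ and $j'\ge g'+1$. Therefore
\[
2p\le2\min(g,g')+2+2\min(H-g,H'-g')\le H+H'+2-|g-g'|.
\]
The two inequalities give $|g-g'|\le10P+2\le11P$.
\end{proof}

\begin{claim}\label{claim:arcs}
An arc can be matched by $\cM$ only with an arc of the same link.
\end{claim}

\begin{proof}
The two tokens of an arc have locations at least $2Z-3P=37P$ apart. The two tokens of any other node have the same location. By Claim~\ref{claim:band}, an arc cannot be matched with such a node. Arc tokens that belong to different slots have locations at least $2Z-4P=36P$ apart, so they cannot be matched either.
\end{proof}

Call a stick \emph{idle} if neither of its nodes is matched. Let $u$ and $u'$ be the numbers of idle sticks in $\bT$ and $\bT'$, and let $b$ be the number of matched pairs of arcs. By Claim~\ref{claim:arcs}, a stick of $\bT'$ that is not idle has a partner, so $p=H'-u'$. A stick of $\bT$ that is not idle and has no partner is matched into singletons. Only one of its nodes can then be matched, because singletons are not related by ancestry. Hence
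\begin{equation}\label{eq:budget}
|\cM|\le2p+(H-p-u)+b=\mu_0-u-u'+b.
\end{equation}

For each channel, list from left to right the matched pairs of arc tokens that belong to its slots. By~\eqref{eq:shift}, all shifts in the list of channel $c$ have the form $cP+xM$ with $x\in[0\dd N-1]$. A \emph{change} is a pair of consecutive entries in one list with different shifts. Let $\kappa$ be the total number of changes.

Between the two entries of a change, the numbers of sticks in $\bT$ and in $\bT'$ differ by at least $M$. There is no singleton in this stretch, so its sticks can be matched only with one another. At least $M$ of them are therefore idle. Different changes have disjoint stretches, so $u+u'\ge\kappa M$.

On the other hand, suppose that $j\ge1$ pairs of arcs of one link are matched. Their tokens at the tail are consecutive in the list and have distinct shifts, which gives $j-1$ changes. There are $3d$ links, so $b\le3d+\kappa$. If $\kappa\ge1$, then~\eqref{eq:budget} yields
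\[
|\cM|\le\mu_0+3d-\kappa(M-1)\le\mu_0,
\]
which is at most the claimed value.

If $\kappa=0$, then all shifts in the list of channel $c$ equal $cP+x_cM$ for a single $x_c$. We choose $x_c$ arbitrarily if the list is empty. By~\eqref{eq:shift}, the only arcs of link $(c,e)$ that can be matched are those of index $x_c$ in $\bT$ and $x_{c+1}$ in $\bT'$. Both exist only if $e\in A_{x_c}\cap B_{x_{c+1}}$. So $b\le\sum_c|A_{x_c}\cap B_{x_{c+1}}|$, and~\eqref{eq:budget} completes the proof.\qed

\subsection{Unbalanced instances and the proof of Main Theorem~\ref{thm:clique}}

To handle trees of different sizes, we combine many instances that share their second forest.

\begin{lemma}\label{lem:or}
Let $\bT_1,\dots,\bT_t$ and $\bT'$ be forests, and let $\ell=|\bT'|+1$. In linear time we can construct trees $\bF$ and $\bF'$, of sizes $1+\sum_i(\ell+|\bT_i|)$ and $2\ell$, such that $\mu(\bF,\bF')=\ell+1+\max_i\mu(\bT_i,\bT')$.
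\end{lemma}

\begin{proof}
Adding a new root to each of two forests increases $\mu$ by exactly $1$. Indeed, the two roots can always be matched with each other, and by ancestry at most one pair of a mapping contains a root.

Put a \emph{stem} of $\ell$ nodes on top of each $\bT_i$ and on top of $\bT'$, by adding a new root $\ell$ times. Call the resulting trees $\hat\bT_i$ and $\hat\bT'$. Then $\mu(\hat\bT_i,\hat\bT')=\ell+\mu(\bT_i,\bT')$. Consider a largest mapping between the forest $\hat\bT_1,\dots,\hat\bT_t$ and $\hat\bT'$. It has at least $\ell>|\bT'|$ pairs, so it uses a node of the stem of $\hat\bT'$. All other nodes of $\hat\bT'$ are ancestors or descendants of that node, so the mapping uses only one tree $\hat\bT_i$. Its size is thus $\ell+\max_i\mu(\bT_i,\bT')$. Add one more root on each side to get $\bF$ and $\bF'$.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:clique}]
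We may assume $\eps\le1$. Fix integers $q\ge1$ and $s\ge0$. Let $G$ be a graph on $[1\dd d]$, in which we look for a clique of size $3q+s$. Identify $[0\dd N-1]$ with the $q$-tuples of vertices, so that $N=d^q$. Let $B_x$ be the set of vertices adjacent to all vertices of $x$. For an $s$-tuple $z$, let $A^z_x$ be the set of vertices of $x$ if $x$ and $z$ together form a clique on $q+s$ distinct vertices. Otherwise let $A^z_x$ be empty.

The sum $\sum_c|A^z_{x_c}\cap B_{x_{c+1}}|$ is at most $3q$. Equality holds exactly if each $x_c$ forms a $(q+s)$-clique with $z$, and every vertex of $x_c$ is adjacent to every vertex of $x_{c+1}$. Since $G$ has no loops, this means that $x_0,x_1,x_2,z$ form a clique of size $3q+s$.

Apply Lemma~\ref{lem:gadget} for each $z$. All these instances share $\bT'$ and $\mu_0$, so we can combine them by Lemma~\ref{lem:or}. We obtain trees of sizes $\Theta(d^{q+s+2})$ and $\Theta(d^{q+2})$ whose distance tells whether the clique exists. The construction takes time linear in their size.

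For (i), take $s=0$. An $\Oh(n^{\omega-\eps})$-time algorithm for \TED{} detects $3q$-cliques in time $\Oh(d^{(q+2)(\omega-\eps)})$. For $q\ge7/\eps$ this is $\Oh(d^{\omega q-1})$, which contradicts Hypothesis~\ref{hyp:clique}.

For (ii), take $s=\lfloor(\gamma-1)(q+2)\rfloor$. Here $m=\Theta(d^{q+2})$. Repeat some of the instances in Lemma~\ref{lem:or} so that $n=\Theta(m^\gamma)$; then $n=\Oh(d^{q+s+3})$. A combinatorial $\Oh(nm^{2-\eps})$-time algorithm detects cliques of size $3q+s$ in time $\Oh(d^{3q+s+7-\eps(q+2)})$. For $q\ge8/\eps$ this is $\Oh(d^{3q+s-1})$, which contradicts Hypothesis~\ref{hyp:comb}.
\end{proof}

\section{Reduction from Bounded-Difference Min-Plus Product to Tree Edit Distance}\label{sec:equiv}

In this section we prove Main Theorem~\ref{thm:equiv}. The implication from (a) to (b) is Main Theorem~\ref{thm:algo} with $w=m$. The converse follows from the next lemma. As in~\cite{BGMW20}, linear terms in the gains force certain indices to be equal. We spread the large weights of that approach over many matched pairs, so that each pair has a small gain.

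\begin{lemma}\label{lem:bd}
Let $N,\Delta\ge1$ be integers, and let $A,B$ be $\Delta$-bounded-difference matrices indexed by $[0\dd N]^2$ with $A[0,0]=B[0,0]=0$. In time $\Oh(N^2)$ we can construct two trees of size $\Oh(N)$, with integer costs in $[6\Delta\dd12\Delta]$ and with nodes $u_0,\dots,u_N$ and $u'_0,\dots,u'_N$ respectively, such that for all $i,j$,
\[
\simi(\sub(u_i),\sub(u'_j))=\Delta(8N+i+j)+(A\star B)[i,j].
\]
\end{lemma}

The condition $A[0,0]=B[0,0]=0$ can be arranged by subtracting constants. So one call to \ATED{} yields the whole product, as required.

\begin{proof}
\emph{Two functions.} For $s,t\in[0\dd N]$ let
\[
g_1(s,t)=A[t,s]+\Delta(4N-s-t),\qquad g_2(s,t)=B[t,s]+\Delta(4N-s-t).
\]
The entries of $A$ and $B$ have absolute value at most $2\Delta N$, so $0\le g_a\le6\Delta N$ for $a\in\{1,2\}$. Increasing $s$ or $t$ by one decreases $g_a$ by an amount in $[0\dd2\Delta]$. For $s,t\in[0\dd2N]$ let
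\[
f_a(s,t)=\min\big\{g_a(\min(s,N),\min(t,N)),\ 6\Delta(2N-\max(s,t))\big\}.
\]
Then $f_a$ is non-negative, non-increasing in both arguments, equal to $g_a$ on $[0\dd N]^2$, and zero when $\max(s,t)=2N$. Moreover, $0\le f_a(s,t)-f_a(s+1,t+1)\le6\Delta$.

\emph{The trees.} The first tree has a downward path $u_N,\dots,u_0$. From $u_0$ hang two \emph{arms}, first arm $1$ and then arm $2$. Arm $a$ is a downward path $p^a_0,\dots,p^a_{2N-1}$. Each $u_t$ with $t\ge1$ gets a leaf of type $0$ as its first child. Each $p^a_t$ with $t<N$ gets a leaf of type $a$ as its last child.

The second tree has a path $u'_N,\dots,u'_0$ and arms $q^a_0,\dots,q^a_{2N-1}$ in the same arrangement. Each $u'_t$ with $t\ge1$ gets a leaf of type $2$ as its last child. Each $q^a_t$ with $t<N$ gets a leaf of type $a-1$ as its first child.

Two leaves of the same type have gain $2\Delta$. The pair $(p^a_s,q^a_t)$ has gain $f_a(s,t)-f_a(s+1,t+1)$. All other pairs have gain $0$. To realize these gains, give every node its own label, let insertions and deletions cost $6\Delta$, and let $\delta(v,v')=12\Delta-\eta(v,v')$.

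\emph{Lower bound on the similarity.} Fix $\ell\in[0\dd N]$, and match the following five groups.
\begin{enumerate}[nosep]
\item The $i$ leaves of type $0$ in $\sub(u_i)$ with the leaves of $q^1_0,\dots,q^1_{i-1}$.
\item The nodes $p^1_{\ell+h}$ with $q^1_{i+h}$, for all $h\ge0$ for which both exist.
\item The leaves of $p^1_0,\dots,p^1_{\ell-1}$ with the leaves of $q^2_0,\dots,q^2_{\ell-1}$.
\item The nodes $p^2_{j+h}$ with $q^2_{\ell+h}$, for all $h\ge0$ for which both exist.
\item The leaves of $p^2_0,\dots,p^2_{j-1}$ with the $j$ leaves of type $2$ in $\sub(u'_j)$.
\end{enumerate}
Leaves within a group are matched from left to right. In both trees, the tokens of the five groups appear in this order, so we get a mapping. The gains in each arm telescope, and the total gain is
\[
2\Delta(i+\ell+j)+g_1(\ell,i)+g_2(j,\ell)=\Delta(8N+i+j)+A[i,\ell]+B[\ell,j].
\]

\emph{Upper bound on the similarity.} Take a mapping of $\sub(u_i)$ and $\sub(u'_j)$ and remove its pairs of gain $0$. Let $(p^a_{s_a},q^a_{t_a})$ be its topmost pair in arm $a$, and put $s_a=t_a=2N$ if there is none. The pairs in arm $a$ increase strictly in both indices, and $f_a$ is non-negative and non-increasing. So their gains sum to at most $f_a(s_a,t_a)$.

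A leaf of type $a$ below $p^a_{s_a}$ could be matched only with a leaf below $q^a_{t_a}$, and those have type $a-1$. Hence the first tree has at most $\min(s_a,N)$ matched leaves of type $a$. Likewise, the second tree has at most $\min(t_a,N)$ matched leaves of type $a-1$. Replace each $s_a$ and $t_a$ by its minimum with $N$; this does not decrease $f_a(s_a,t_a)$. The total gain is then at most
\[
2\Delta\big(\min(i,t_1)+\min(s_1,t_2)+\min(s_2,j)\big)+g_1(s_1,t_1)+g_2(s_2,t_2).
\]
Since $2\min(x,y)=x+y-|x-y|$, this equals
\[
\Delta(8N+i+j)+A[t_1,s_1]+B[t_2,s_2]-\Delta\big(|i-t_1|+|s_1-t_2|+|s_2-j|\big).
\]
Both matrices are $\Delta$-bounded-difference, so the last expression is at most $\Delta(8N+i+j)+A[i,s_1]+B[s_1,j]$.
\end{proof}

\end{document}
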